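\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\kb}{\overline{k}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Cor}{Cor}

\title[$R$-equivalence and rational equivalence on surfaces]
{$R$-equivalence and rational equivalence on rational surfaces over $p$-adic fields and number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that $R$-equivalence can be strictly finer than rational equivalence on a geometrically rational surface over any number field, and over any $p$-adic field with $p$ odd. Over each of these fields, one rational equivalence class on a conic bundle can contain arbitrarily many $R$-equivalence classes. We also give examples which are del Pezzo surfaces of degree $1$.
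\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over a field $k$ of characteristic $0$. Following Manin \cite{Manin}, two points of $X(k)$ are \emph{$R$-equivalent} if they can be joined by a chain of pairs $(f(0),f(\infty))$, where $f\colon\PP^1_k\to X$ is a $k$-morphism. Such points are rationally equivalent as zero-cycles, so there is a map
\begin{equation}\label{eq:map}
X(k)/R\longrightarrow \CH_0(X).
\end{equation}
We write $A_0(X)\subset\CH_0(X)$ for the subgroup of classes of degree $0$.

Suppose that $X$ is a geometrically rational surface. Colliot-Th\'el\`ene and Sansuc asked whether its universal torsors are stably $k$-rational once they have a rational point, and showed that this would make \eqref{eq:map} injective \cite[Proposition 2.8.12]{CTS87}. The answer is positive for Ch\^atelet surfaces \cite{CTSSD}, for conic bundles with four singular fibers \cite{CTSk}, and for del Pezzo surfaces of degree $4$ \cite{TZ}. Kanevsky, Salazar and Harvey \cite{KSH} tested the injectivity on some cubic surfaces over $2$-adic fields, and found no counterexample.

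Recently Scavia, Tschinkel and Zhang \cite{STZ} constructed universal torsors with rational points which are not stably rational. They also showed that \eqref{eq:map} need not be injective over the function fields $\QQ(s,t)$, $\QQ(t)$ and $\QQ_p(t)$. As they point out, their examples leave open the injectivity of \eqref{eq:map} over number fields.

In this note we settle this question, and its analogue over $p$-adic fields with $p$ odd, in the negative. For $a\in k^*$ and a monic separable polynomial $P$ of even degree, let $X(a,P)$ be the standard smooth projective model of the surface
\[
y^2-az^2=P(x).
\]
It is a conic bundle over the $x$-line, and its fiber at $\infty$ is a smooth conic with a rational point. Here is the simplest example.

\begin{thm}\label{thm:example}
Let $X$ be the conic bundle over $\QQ$ given by
\[
y^2+z^2=\bigl((x^2-3)^2-9x\bigr)\bigl((x^2-3)^2-18x\bigr).
\]
Let $M_0$ be the point $(x,y,z)=(0,9,0)$, and let $M_\infty$ be a rational point over $x=\infty$. Then $M_0$ and $M_\infty$ are rationally equivalent over $\QQ$. They are not $R$-equivalent, even over $\QQ_3$.
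\end{thm}

In general we have the following.

\begin{thm}\label{thm:many}
Let $n\geq1$.
\begin{enumerate}
\item Let $k$ be a finite extension of $\QQ_p$, with $p$ odd. There is a surface $X=X(a,P)$ over $k$, with $\deg P=8n$, such that $A_0(X)=0$ and $X(k)$ has at least $n+1$ $R$-equivalence classes.
\item Let $k$ be a number field and $v$ a finite place not dividing $2$. There is a surface $X(a,P)$ over $k$, with $\deg P=8n$, having $n+1$ rational points which are pairwise rationally equivalent over $k$, and no two of which are $R$-equivalent over $k_v$.
\end{enumerate}
\end{thm}

In (1) the set $X(k)/R$ is necessarily finite, by a theorem of Koll\'ar \cite{Kollar}. The injectivity also fails for del Pezzo surfaces.

\begin{thm}\label{thm:dP}
Let $k$ be a number field, or a finite extension of $\QQ_p$ with $p$ odd. There is a del Pezzo surface of degree $1$ over $k$, with a conic bundle structure, on which two rational points are rationally equivalent but not $R$-equivalent.
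\end{thm}

These del Pezzo surfaces are $k$-unirational by \cite[Corollary 8]{KM}.

The evaluation of Brauer classes, and of torsors under tori, factors through $\CH_0(X)$ (see \cite[Proposition 12]{CTS77}). So in all our examples the points are Brauer equivalent and lift to the same universal torsor. Thus neither the Brauer group nor descent computes $R$-equivalence on rational surfaces over these fields. It also follows that this torsor is not stably rational. For the surfaces $X(a,P)$, this cannot be seen by the third unramified cohomology of the torsor, the invariant used in \cite[Theorem 1.1]{STZ}, which is constant by \cite[Th\'eor\`eme 5.1]{Cao}.

The observation behind the proofs is as follows. Suppose that several singular fibers lie $p$-adically close to a quadratic point $g(x)=0$ of the base. A symbol $(a,g(x))$ which is ramified on $X$ can then still be constant on every rational curve. The reason is that the equations of these fibers, pulled back to the curve, have nearly the same coefficients, and so their roots are distributed in the same way. The closest earlier argument is \cite[Proposition 3.1]{STZ}, which also studies a rational curve through its reductions at all scales. That argument needs two independent classes in the value group modulo $2$, which a $p$-adic field does not have. Singular fibers that collide at a quadratic point also occur in \cite[Section 2]{STZ}, where they produce unramified cohomology classes.

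We use that $p$ is odd in an essential way, and we prove nothing over $2$-adic fields. Nor do we decide the case of del Pezzo surfaces of degree $2$ or $3$.

\section{$R$-equivalence and singular fibers}

By a \emph{conic bundle} we mean a smooth projective surface $X$ with a morphism $x\colon X\to\PP^1$, each geometric fiber of which is a smooth conic or a union of two distinct lines in a plane. The singular fibers of $X(a,P)$ lie over the roots of $P$, and their components are $y=\pm\sqrt a\,z$. We write $(a,b)$ for the class of a quaternion algebra in the Brauer group. For a finite extension $E/k$ and $a\in k^*$, $b\in E^*$, we have the projection formula $\Cor_{E/k}(a,b)=(a,N_{E/k}b)$.

In this section $k$ is a finite extension of $\QQ_p$ with $p$ odd. Let $|\cdot|$ be the absolute value of $\kb$, and let $\mf=\{c\in\kb: |c|<1\}$. Note that squaring is a bijection of $1+\mf$.

\begin{prop}\label{prop:invariant}
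Let $X$ be a conic bundle over $k$, let $a\in k^*$, and let $g\in k[x]$ be monic, irreducible and of degree $2$. Let $\theta\in\kb$ be a root of $g$, and put
\[
K=k(\theta),\qquad r=\min_{c\in k}|\theta-c|>0.
\]
Assume the following.
\begin{itemize}
\item[$(*)$] For every $\sigma\in\Gal(\kb/K)$ with $\sigma(\sqrt a)=-\sqrt a$, there is a singular fiber over a point $t\in\kb$ with $|t-\theta|<r$ whose two components are interchanged by $\sigma$.
\end{itemize}
Define $\beta\colon X(k)\to\Br(k)$ by $\beta(M)=(a,g(x(M)))$ if $x(M)\ne\infty$, and $\beta(M)=0$ if $x(M)=\infty$. Then $\beta$ is constant on $R$-equivalence classes.
\end{prop}

\begin{proof}
Let $f\colon\PP^1_k\to X$ be a morphism. We must show that $\beta(f(0))=\beta(f(\infty))$, and we may assume that $x\circ f$ has degree $d>0$. Write $x\circ f=A/B$, where
\[
A=\sum_{j=0}^d A_ju^j,\qquad B=\sum_{j=0}^d B_ju^j
\]
are coprime polynomials in $k[u]$. Put
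\[
H=A-\theta B=\sum_{j=0}^d h_ju^j\in K[u].
\]
Since $\theta\notin k$, we have $h_j=0$ only if $A_j=B_j=0$. In particular $h_0h_d\neq0$. The points $f(0)$ and $f(\infty)$ lie over $(A_0:B_0)$ and $(A_d:B_d)$, and $g$ has even degree, so
\begin{equation}\label{eq:difference}
\beta(f(0))-\beta(f(\infty))=\bigl(a,N_{K/k}(h_0/h_d)\bigr).
\end{equation}

We group the roots of $H$ according to their cosets modulo $1+\mf$. For a coset $D\in\kb^*/(1+\mf)$, let
\[
H_D=\prod_{\rho\in D}(u-\rho),
\]
where $\rho$ runs over the roots of $H$ in $D$ with multiplicities. Let $m_D=\deg H_D$. If $m_D>0$, the stabilizer of $D$ in $\Gal(\kb/K)$ is open. Let $K_D$ be its fixed field, so that $H_D\in K_D[u]$. Then
\[
h_0/h_d=\prod_D N_{K_D/K}\bigl(H_D(0)\bigr),
\]
where $D$ runs over representatives of the $\Gal(\kb/K)$-orbits of cosets with $m_D>0$. By \eqref{eq:difference} and the projection formula, it is enough to show that $(a,H_D(0))=0$ in $\Br(K_D)$. This follows from the two claims below.

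\smallskip
\emph{Claim 1. If $m_D$ is even, then $H_D(0)$ is a square in $K_D$.}

Write $m_D=2e$. Then $H_D(0)$ lies in the coset $D^{2e}$, so it has exactly one square root in the coset $D^e$. The group $\Gal(\kb/K_D)$ fixes $H_D(0)$ and preserves $D^e$. Hence it fixes this square root.

\smallskip
\emph{Claim 2. If $m_D$ is odd, then $a$ is a square in $K_D$.}

Suppose not, and choose $\sigma\in\Gal(\kb/K_D)$ with $\sigma(\sqrt a)=-\sqrt a$. By $(*)$ there is a singular fiber $L+L'$ over a point $t$ with $|t-\theta|<r$ such that $\sigma(L)=L'$.

We first compare $H$ with $H'=A-tB=\sum h'_ju^j$. As $A_j,B_j\in k$, the definition of $r$ gives $|h_j|\geq r|B_j|$. On the other hand $h'_j-h_j=(\theta-t)B_j$. Therefore
\[
h'_j\in h_j(1+\mf)\quad\text{for all } j.
\]
Choose $\rho\in D$, and let $\lambda$ be a coefficient of $H(\rho w)\in\kb[w]$ of largest absolute value. The polynomials $H(\rho w)/\lambda$ and $H'(\rho w)/\lambda$ have integral coefficients and the same nonzero reduction modulo $\mf$. The multiplicity of $w=1$ as a root of this reduction is the number of roots of $H$ in $D$, and it is also the number of roots of $H'$ in $D$. So $H'$ has exactly $m_D$ roots in $D$.

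On the affine line, the divisor of $H'$ is $f^*L+f^*L'$. Since $f$ is defined over $k$, the automorphism $\sigma$ carries $f^*L$ to $f^*L'$. It also preserves $D$. Thus the parts of $f^*L$ and of $f^*L'$ supported in $D$ have the same degree, and $m_D$ is even. This is a contradiction.
\end{proof}

\section{Rational equivalence on conic bundles}

In this section $k$ is any field of characteristic $0$. The two lemmas below are standard in the theory of zero-cycles on conic bundles (compare \cite{CTCoray}, \cite{Bloch}, \cite{CTS81}). We include the short proofs.

\begin{lem}\label{lem:norm}
Let $X$ be a conic bundle over $k$, and let $\mcA$ be the quaternion algebra over $k(x)$ attached to its generic fiber. Let $\zeta$ be a zero-cycle on $X$ with $x_*\zeta=\Div(f)$, where $f\in k(x)^*$ is a reduced norm of $\mcA$. Then $\zeta=0$ in $\CH_0(X)$.
\end{lem}

\begin{proof}
We first find a cycle $\zeta'$, rationally equivalent to $0$, with $x_*\zeta'=\Div(f)$. If $\mcA$ is split, push $\Div(f)$ forward by a section. Otherwise $f=N_{E/k(x)}(q)$ for an element $q$ of some quadratic subfield $E\subset\mcA$. The generic fiber has an $E$-point. So the smooth projective curve with function field $E$ maps to $X$ over $\PP^1$, and we let $\zeta'$ be the image of $\Div(q)$.

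Now $\zeta-\zeta'$ is a sum of cycles of degree $0$ supported on closed fibers. Each of these is rationally equivalent to $0$ on its fiber. On a smooth conic this holds because $\operatorname{Pic}^0$ vanishes. On a singular conic, every closed point is rationally equivalent to a multiple of the singular point, as one sees on the normalization.
\end{proof}

\begin{lem}\label{lem:criterion}
Let $\zeta$ be a zero-cycle on $X(a,P)$ supported away from the singular fibers, with $x_*\zeta=\Div(f)$. Assume that $(a,f(t))=0$ in $\Br(k(t))$ for every root $t$ of $P$. Then $\zeta=0$ in $\CH_0(X(a,P))$.
\end{lem}

\begin{proof}
The norm form of $\mcA$ is $\nu=\langle1,-a\rangle\otimes\langle1,-P\rangle$. Consider the form $\varphi=\nu\otimes\langle1,-f\rangle$ over $k(x)$, and its second residues at the closed points of the affine line.

At a root $t$ of $P$, the residue is a scalar multiple of $\langle1,-a\rangle\otimes\langle1,-f(t)\rangle$, which is hyperbolic by assumption. Let $\xi$ be any other closed point. If $f$ has even order at $\xi$, the residue is $0$. If $f$ has odd order, the residue is a scalar multiple of $\langle1,-a\rangle\otimes\langle1,-P(\xi)\rangle$. In this case $\zeta$ has a point of odd degree over $k(\xi)$ on the fiber over $\xi$. So this conic is split, and the residue is again hyperbolic.

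By Milnor's theorem \cite[Chapter IX, \S3]{Lam}, a class in the Witt group $W(k(x))$ with no second residues on the affine line comes from $W(k)$. Moreover $W(k)$ injects into $W(k((1/x)))$, and $\varphi$ is hyperbolic over $k((1/x))$ because $P$ is a square there. Hence $\varphi$ is hyperbolic, that is, $\nu\cong f\nu$. So $\nu$ represents $f$, and Lemma \ref{lem:norm} applies.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}

Here $a=-1$ and $P=F_1F_2$, where $F_c=(x^2-3)^2-9cx$. Let $\theta=\sqrt3\in\overline{\QQ}_3$ and $K=\QQ_3(\theta)$. For $c=1,2$, consider the equation
\begin{equation}\label{eq:hensel}
s^4-1=\sqrt{c\theta}\,s.
\end{equation}
If $s$ is a solution, then $t=\theta s^2$ is a root of $F_c$. Equation \eqref{eq:hensel} has four distinct solutions, since it reduces to $s^4=1$, and no two of them are negatives of each other. So $F_c$ is separable. As $F_1-F_2=9x$ and $F_1(0)\neq0$, so is $P$.

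A root $t$ of $F_c$ satisfies
\[
t=\frac1c\Bigl(\frac{t^2-3}{3}\Bigr)^2,
\]
so it is a sum of two squares in $\QQ(t)$. Thus $(-1,t)=0$ in $\Br(\QQ(t))$. By Lemma \ref{lem:criterion} with $f=x$, the points $M_0$ and $M_\infty$ are rationally equivalent.

Next we apply Proposition \ref{prop:invariant} over $\QQ_3$ with $g=x^2-3$. Here $r=|\theta|$. By Hensel's lemma, \eqref{eq:hensel} has a solution $s\in K(\sqrt{c\theta})$ with $|s-1|<1$. It gives a root $t_c\in K(\sqrt{c\theta})$ of $P$ with $|t_c-\theta|<r$.

Let $\sigma\in\Gal(\overline{\QQ}_3/K)$ change the sign of $\sqrt{-1}$. Since $-2$ is a square in $\QQ_3$, it also changes the sign of $\sqrt2$. So $\sigma$ fixes one of $\sqrt\theta$ and $\sqrt{2\theta}$. It therefore fixes $t_1$ or $t_2$, and it interchanges the components $y=\pm\sqrt{-1}\,z$ of the corresponding fiber. Thus $(*)$ holds. Finally
\[
\beta(M_0)=(-1,-3)\neq0=\beta(M_\infty)\quad\text{in }\Br(\QQ_3).
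\]
Hence $M_0$ and $M_\infty$ are not $R$-equivalent over $\QQ_3$. \qed

\section{Proof of Theorem \ref{thm:many}}

\begin{proof}[Proof of (1)]
Let $\pi$ be a uniformizer of $k$, and let $a$ be any unit which is not a square. Put $K=k(\sqrt\pi)$, and write $c\mapsto\bar c$ for its nontrivial automorphism over $k$. Choose an odd integer $m>0$ such that $r=|\pi|^{m/2}$ is smaller than $|j-l|$ for all integers $0\leq j<l\leq n$. For $1\leq j\leq n$, put
\[
g_j=(x-j)^2-\pi^m,\qquad \theta_j=j+(\sqrt\pi)^m.
\]
Then $\theta_j$ is a root of $g_j$, and its distance to $k$ is $r$.

For each $j$, choose two distinct elements $c_{j1},c_{j2}\in K$ with $|c_{ji}-\theta_j|<r$. The $4n$ elements $c_{ji},\bar c_{ji}$ are distinct, and we call them the \emph{centers}. Choose $\epsilon\in K^*$ of odd valuation, so small that $\delta=|\epsilon|^{1/2}$ is less than $r$ and less than the distance between any two centers. Put $\epsilon_1=\epsilon$ and $\epsilon_2=a\epsilon$, and define
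\[
F_{ji}=\bigl((x-c_{ji})^2-\epsilon_i\bigr)\bigl((x-\bar c_{ji})^2-\bar\epsilon_i\bigr)\in k[x],
\qquad P=\prod_{j,i}F_{ji}.
\]
The closed discs of radius $\delta$ about the centers are disjoint, and each contains two distinct roots of $P$. So $P$ is separable of degree $8n$. Each $F_{ji}$ is irreducible over $k$, because $\epsilon_i$ is not a square in $K$. Let $X=X(a,P)$.

Let $E\subset\kb$ be a finite extension of $k$, and let $\xi\in E$. If $\xi$ is at distance greater than $\delta$ from both $c_{ji}$ and $\bar c_{ji}$, then
\[
F_{ji}(\xi)\in\bigl((\xi-c_{ji})(\xi-\bar c_{ji})\bigr)^2(1+\mf),
\]
and so $F_{ji}(\xi)$ is a nonzero square in $E$. This has two consequences.
\begin{itemize}
\item[(a)] For $\xi\in k$, all the $F_{ji}(\xi)$ are nonzero squares in $k$, since $\xi$ is at distance at least $r$ from every center.
\item[(b)] For any $\xi\in E$, all the $F_{ji}(\xi)$, with at most one exception, are nonzero squares in $E$.
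\end{itemize}

By (a) there are points $M_0,\dots,M_n\in X(k)$ with $x(M_j)=j$. We apply Proposition \ref{prop:invariant} with $g=g_j$. An element $\sigma\in\Gal(\kb/K)$ with $\sigma(\sqrt a)=-\sqrt a$ fixes $\sqrt{\epsilon_1}$ or $\sqrt{\epsilon_2}$. Hence it fixes one of the roots $c_{ji}+\sqrt{\epsilon_i}$ of $P$, and interchanges the components of the fiber over it. These roots are at distance less than $r$ from $\theta_j$, so $(*)$ holds. The resulting invariant $\beta_j$ satisfies
\[
\beta_j(M_j)=(a,-\pi^m)\neq0,\qquad \beta_j(M_l)=0\quad(l\neq j),
\]
because $g_j(l)\in(l-j)^2(1+\mf)$ is a square for $l\ne j$. So no two of $M_0,\dots,M_n$ are $R$-equivalent.

It remains to show that $A_0(X)=0$. By the moving lemma, a class in $A_0(X)$ is represented by a cycle $\zeta=\sum n_MM$ supported away from the singular fibers and from the fiber at $\infty$. Put $\xi_M=x(M)\in k(M)$. Then $x_*\zeta=\Div(f)$, where
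\[
f=\prod_M N_{k(M)/k}(x-\xi_M)^{n_M}.
\]
We have $(a,P(\xi_M))=0$ in $\Br(k(M))$, since $M$ lies on the fiber over $\xi_M$. By (b), it follows that $(a,F_{ji}(\xi_M))=0$ for all $j,i$. If $t$ is a root of $F_{ji}$, then
\[
\Cor_{k(t)/k}(a,f(t))=\sum_M n_M\Cor_{k(M)/k}\bigl(a,F_{ji}(\xi_M)\bigr)=0.
\]
Corestriction is injective on the Brauer groups of $p$-adic fields, so $(a,f(t))=0$. By Lemma \ref{lem:criterion}, $\zeta$ is rationally equivalent to $0$.
\end{proof}

To pass to number fields, we approximate $P$ while keeping control of its values at $0,\dots,n$. This is a simple form of a device of Salberger \cite{Salberger}.

\begin{proof}[Proof of (2)]
Choose $a\in k^*$ which is a unit and a nonsquare at $v$. For a place $w$ of $k$, say that a monic polynomial in $k_w[x]$ of degree $8n$ is \emph{admissible} if it is separable, does not vanish at $0,\dots,n$, and satisfies
\[
(a,j-t)=0\quad\text{in }\Br(k_w(t))
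\]
for every root $t$ and all $0\leq j\leq n$. Under a small change of the coefficients, each root $t$ moves to a nearby root generating the same field over $k_w$. So admissibility is an open condition.

Let $P_v\in k_v[x]$ be the polynomial constructed in (1). It is admissible, by (a) and the injectivity of corestriction. Moreover $(*)$ holds for $g_1,\dots,g_n$ on $X(a,P)$ for every monic $P$ of degree $8n$ close to $P_v$, by the same continuity of the roots. For $w\neq v$, put
\[
P_w=\prod_{i=1}^{4n}\bigl((x-i)^2-a\bigr).
\]
This is admissible because $a$ is a square in each $k_w(t)$.

Choose a place $v_0$ at which $a$ is a square. Let $S$ be a finite set of places containing $v$, $v_0$, the infinite places, and all places at which $2a\cdot n!$ is not a unit. Put $S'=S\setminus\{v_0\}$. By strong approximation, the ring $\OO_S$ of $S$-integers is dense in $\prod_{w\in S'}k_w$.

For each $w\in S'$, the value $P_w(j)$ is represented by the form $y^2-az^2$ over $k_w$. Hence we can choose first a nonzero $y_j\in\OO_S$, and then $z_j\in1+y_j\OO_S$, such that $y_j^2-az_j^2$ is as close as we like to $P_w(j)$ for all $w\in S'$. Let $L\in\OO_S[x]$ be the polynomial of degree at most $n$ with $L(j)=y_j^2-az_j^2$ for $0\leq j\leq n$. Let $Q_w$ be the quotient in the division of $P_w$ by $\Lambda=x(x-1)\cdots(x-n)$. Choose a monic $Q\in\OO_S[x]$ of degree $7n-1$ close to $Q_w$ for all $w\in S'$, and put
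\[
P=L+\Lambda Q\in\OO_S[x].
\]
Then $P$ is monic of degree $8n$ and close to $P_w$ for all $w\in S'$. So we may assume that it is admissible at these places, and that $(*)$ holds at $v$ for each $g_j$. The surface $X=X(a,P)$ has the rational points $M_j=(j,y_j,z_j)$. As in (1), the invariants $\beta_j$ show that no two of them are $R$-equivalent over $k_v$.

Let $t$ be a root of $P$. We claim that $(a,j-t)=0$ in $\Br(k(t))$, and it is enough to check this at each place of $k(t)$. Above $S'$ it holds by admissibility, and above $v_0$ it holds because $a$ is a square. Consider a place above some $w\notin S$. There $2a$ is a unit and $j-t$ is integral, so the symbol vanishes if $j-t$ is a unit. If $j-t$ is not a unit, then $w$ divides $P(j)=y_j^2-az_j^2$. Since $y_j$ and $z_j$ are coprime, $a$ is then a square in $k_w$, and the symbol vanishes again. This proves the claim.

Lemma \ref{lem:criterion}, applied to $f=(x-j)/x$, now shows that $M_j$ is rationally equivalent to $M_0$ for $1\leq j\leq n$.
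\end{proof}

\section{Proof of Theorem \ref{thm:dP}}

If $k$ is a number field, fix a finite place $v$ not dividing $2$. If $k$ is $p$-adic, put $k_v=k$.

We use conic bundles defined by quadratic forms
\begin{equation}\label{eq:331}
AU^2+2BUV+CV^2+2(DU+EV)W+\ell W^2,
\end{equation}
where $A,B,C$ are cubic forms, $D,E$ are quadratic forms, and $\ell$ is a linear form in homogeneous coordinates $(x:x_0)$ on $\PP^1$. We usually set $x_0=1$; near $\infty$ one divides the equation by $x^3$ and uses the coordinates $(U:V:W/x)$. The determinant of \eqref{eq:331} is a binary form of degree $7$. If its roots are distinct, we get a conic bundle $X$ with $7$ singular fibers, so that $K_X^2=1$.

Let $\mcN$ be the affine space of those forms \eqref{eq:331} which can be written as
\[
\Phi=AU^2+2BUV+CV^2+2dUW-xW^2,
\]
where $d$ is a constant, $\deg A\leq2$, and $\deg B,\deg C\leq3$ as polynomials in $x$.

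\begin{lem}\label{lem:general}
A general member of $\mcN$ defines a del Pezzo surface of degree $1$.
\end{lem}

\begin{proof}
Smoothness and the ampleness of $-K_X$ are open conditions, so it is enough to find one such member over $\kb$.

Take a del Pezzo surface $X$ of degree $1$ over $\kb$ and a conic bundle structure on it, with fiber class $\gamma$. We have $h^0(-K_X)=2$ and $h^1(-K_X)=0$. Also $h^0(-K_X-\gamma)=0$, since $-K_X-\gamma$ has anticanonical degree $-1$. So the direct image of $\OO_X(-K_X)$ on $\PP^1$ is $\OO\oplus\OO\oplus\OO(-1)$. The surface $X$ is a family of conics in the associated $\PP^2$-bundle, with $7$ singular fibers, and therefore has an equation \eqref{eq:331}.

Thus a general form \eqref{eq:331} defines a del Pezzo surface. Choose such a form for which $\ell\neq0$ and $D,E$ do not both vanish at the zero of $\ell$. We may take $x=-\ell$ as the first coordinate on $\PP^1$. After a linear change of $U,V$, we may assume that $x$ divides $E$ and does not divide $D$. The quartic form $xA+D^2$ is then not divisible by $x$, and we take one of its linear factors as the second coordinate $x_0$.

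A substitution $W\mapsto W+L_1U+L_2V$, with $L_1,L_2$ linear forms, replaces $(D,E)$ by $(D-xL_1,E-xL_2)$ and does not change $xA+D^2$. So we can arrange that $D=dx_0^2$ and $E=0$. Then $x_0$ divides $A$, and the form lies in $\mcN$.
\end{proof}

For $\Phi\in\mcN$, put $F_\Phi=-(x^2A-2xB+C+d^2x)$. This is a polynomial of degree at most $4$, and
\begin{equation}\label{eq:restrict}
\Phi(-xV,V,W)=-F_\Phi V^2-x(W+dV)^2.
\end{equation}
Let $\mcP$ be the variety of triples $(\Phi,G,L)$, where $\Phi\in\mcN$ and $G,L$ are polynomials with
\[
\deg G\leq2,\qquad \deg L\leq1,\qquad F_\Phi=G^2-xL^2.
\]
The last equation determines $C$ and the coefficient of $x^3$ in $B$ as polynomial functions of the other coefficients. So $\mcP$ is an affine space over $k$. The projection $\mcP\to\mcN$ is surjective over $\kb$. Indeed, we can write $F_\Phi(w^2)=h(w)h(-w)$ with $\deg h\leq4$, and then define $G,L$ by $h(w)=G(w^2)+wL(w^2)$. By Lemma \ref{lem:general}, the triples which define a del Pezzo surface form a nonempty Zariski open subset of $\mcP$.

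The surface defined by $\Phi\in\mcN$ contains the point $M_0=(0:0:1)$ over $x=0$, and the point $M_\infty=(1:0:0)$ over $x=\infty$.

\begin{lem}\label{lem:equivalent}
Let $(\Phi,G,L)\in\mcP(k)$. Assume that $F_\Phi(0)\neq0$ and that the determinant of $\Phi$ has distinct roots. Then $M_0$ and $M_\infty$ are rationally equivalent.
\end{lem}

\begin{proof}
By \eqref{eq:restrict}, the generic fiber has a point over the quadratic extension $k(x)(\sqrt{-xF_\Phi})$ of $k(x)$. So this field embeds in the quaternion algebra $\mcA$. We have $G\neq0$, since $G(0)^2=F_\Phi(0)$. The element $(xL+\sqrt{-xF_\Phi})/G$ has norm
\[
\frac{x^2L^2+xF_\Phi}{G^2}=x.
\]
Since $x_*(M_0-M_\infty)=\Div(x)$, Lemma \ref{lem:norm} applies.
\end{proof}

\begin{lem}\label{lem:open}
There is a nonempty $v$-adic open subset of $\mcP(k_v)$ on which $F_\Phi(0)\neq0$, the determinant of $\Phi$ has distinct roots, and $M_0$ and $M_\infty$ are not $R$-equivalent over $k_v$.
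\end{lem}

\begin{proof}
Let $\pi$ be a uniformizer of $k_v$, and let $\mathbb{F}_q$ be the residue field. Choose a monic quadratic polynomial $g$ with integral coefficients which reduces to the minimal polynomial of a generator of $\mathbb{F}_{q^2}^*$. Let $\theta$ be a root of $g$. Then $K=k_v(\theta)$ is unramified over $k_v$, and the distance from $\theta$ to $k_v$ is $r=1$. The unit $g(0)$ is not a square in $k_v$. In $K$, the element $-1$ is a square and $\theta$ is not. Put $K'=K(\sqrt\theta)$.

Consider the point of $\mcP(k_v)$ given by
\[
G=g+\pi,\quad L=\pi^2,\quad F=G^2-\pi^4x,\quad \Phi=g\cdot(U+xV)^2-FV^2-xW^2.
\]
Here $A=g$, $B=xg$, $C=x^2g-F$ and $d=0$. The polynomial $C$ has degree at most $3$, and $F_\Phi=F$. The determinant of $\Phi$ is $xgF$.

The roots of $F$ are the squares of the solutions of
\begin{equation}\label{eq:hensel2}
g(s^2)+\pi-\pi^2s=0.
\end{equation}
This equation is separable modulo $\pi$, and no two of its solutions are negatives of each other. So $F$ is separable. Also $g(0)$ and $F(0)$ are units, and $F(\theta)=\pi^2(1-\pi^2\theta)\ne0$. Hence the determinant has seven distinct roots.

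We need two of the singular fibers. The fiber over $\theta$ is
\[
F(\theta)V^2+\theta W^2=0.
\]
Since $-F(\theta)$ is a square in $K$, the field of definition of its components over $K$ is $K'$. Next, by Hensel's lemma, \eqref{eq:hensel2} has a solution $s\in K'$ with $|s-\sqrt\theta|<1$. Then $t=s^2$ is a root of $F$ with $|t-\theta|<1$, and the fiber over $t$ is
\[
g(t)(U+tV)^2=s^2W^2,\qquad g(t)=-\pi(1-\pi s).
\]
The field of definition of its components over $K'$ is $K'(\sqrt\pi)$.

These properties persist for all triples close to the given one. That is, the determinant still has distinct roots, among them a root $\theta'\in K$ and a root $t'\in K'$ at distance less than $1$ from $\theta$. Since square classes are open, the components of the fibers over $\theta'$ and $t'$ are still conjugate over $K$ and $K'$, with fields of definition $K'$ and $K'(\sqrt\pi)$ respectively.

For such a triple, we check $(*)$ with $a=\pi$. Let $\sigma\in\Gal(\overline{k_v}/K)$ change the sign of $\sqrt\pi$. If $\sigma$ acts nontrivially on $K'$, it interchanges the components of the fiber over $\theta'$. If it acts trivially on $K'$, it interchanges the components of the fiber over $t'$. So Proposition \ref{prop:invariant} applies, and
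\[
\beta(M_0)=(\pi,g(0))\neq0=\beta(M_\infty).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dP}]
Since $\mcP$ is an affine space and $k$ is dense in $k_v$, the $k$-points in the open set of Lemma \ref{lem:open} are Zariski dense in $\mcP$. So one of them defines a del Pezzo surface of degree $1$. On this surface $M_0$ and $M_\infty$ are rationally equivalent by Lemma \ref{lem:equivalent}, and they are not $R$-equivalent by Lemma \ref{lem:open}.
\end{proof}

\end{document}
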